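\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Compl}{\operatorname{Compl}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\hf}{\tfrac12}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

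\title{Optimal complements on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the least index of a complement of an $\Rr$-complementary surface is one of $1,\dots,11,13,14,17,19$, and that all these values occur. For del Pezzo surfaces the optimal bound is $14$. We also prove that Tian's alpha invariant of a klt del Pezzo surface is at most $\frac{21}{2}$, so an example of Totaro is extremal.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are defined over $\Cc$.

Complements of bounded index exist on surfaces by Shokurov \cite{Sho00}, and on Fano type varieties of any fixed dimension by Birkar \cite{Bir19}. The first explicit bound valid for every $\Rr$-complementary surface is due to Liu \cite[Theorem 1.1]{Liu23}, who found an $n$-complement with $n\leq 192\cdot 84^{128\cdot 42^5}$. Liu and Shokurov lowered this to $192\cdot 11^{128\cdot 11^5}$ \cite[Corollary 1.11]{LS23}. Recently Loginov proved that $n\leq 66$ \cite[Theorem 1.1]{Log26}. His theorem allows a boundary with standard coefficients, and it is sharp in that generality. We determine the exact answer in the setting of \cite{Liu23}, where there is no boundary. Put
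$$\Nn:=\{1,2,3,4,5,6,7,8,9,10,11,13,14,17,19\}.$$

\begin{thm}\label{thm: main}
For every $\Rr$-complementary surface $X/Z\ni z$, the least $n$ such that $X/Z\ni z$ has an $n$-complement belongs to $\Nn$. In particular $n\leq 19$. Every element of $\Nn$ is the least such $n$ for some projective klt surface.
\end{thm}

The two largest values occur only when the anticanonical divisor is rigid.

\begin{thm}\label{thm: 14}
Let $X$ be a projective $\Rr$-complementary surface with $\kappa(-K_X)\geq 1$. Then $X$ has an $n$-complement for some $n\leq 14$ with $n\neq 12$. In particular, every klt del Pezzo surface satisfies $h^0(X,-nK_X)>0$ for some $n\leq 14$, and this bound is sharp.
\end{thm}

Totaro \cite[Section 8]{Tot22} constructed a klt del Pezzo surface $X_{154}\subset\Pp(77,45,19,14)$ with $-K_X=\Oo_X(1)$ and $\alpha(X)=\frac{21}{2}$, and proposed that no klt del Pezzo surface has a larger $\alpha$-invariant. The best previous upper bound is $66$ \cite[Corollary 1.3]{Log26}. We confirm Totaro's prediction, and obtain the optimal form of \cite[Corollary 1.4]{Liu23}.

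\begin{thm}\label{thm: alpha}
Let $X$ be a projective klt surface with $K_X\not\equiv 0$ and $|-K_X|_{\Qq}\neq\emptyset$. Then $\alpha(X)\leq 19$. If $-K_X$ is ample, then $\alpha(X)\leq\frac{21}{2}$. Both bounds are attained.
\end{thm}

When $X$ is klt and $K_X\equiv 0$, the integer $n$ in Theorem \ref{thm: main} is the index of $K_X$. This case was studied by Zhang \cite{Zha91} and Blache \cite{Bla95}, who obtained the bound $21$. The sharp bound $19$ in this case is due to Esser, Totaro and Wang \cite[Proposition 6.1]{ETW22}. We do not use these results.

Our starting point is \cite[Lemma 2.4]{Log26}: for an exceptional surface, the cyclic cover attached to a complement of least index has geometric genus one. We observe that its \emph{logarithmic} geometric genus is also one. As there is no boundary, the cover is \'etale outside the complement, and a count of Euler numbers gives $n\leq 22$. A Chevalley--Weil type identity then excludes $12,15,16,18,20,21,22$. For $n=17,19$, we study $2$-forms with a double pole and show that the support of the complement is negative definite.

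\section{Preliminaries}

Our conventions for pairs are those of \cite{KM98}, except that $a(E,X,B)$ denotes the log discrepancy. Surfaces are normal. We write $e(\cdot)$ for the topological Euler number and $\varphi$ for Euler's function. Standard facts on smooth surfaces can be found in \cite{BHPV04}.

\begin{defn}
An \emph{$\Rr$-complement} of $X/Z\ni z$ is a boundary $B$ such that $(X,B)$ is lc and $K_X+B\sim_{\Rr}0$ over a neighborhood of $z$. It is an \emph{$n$-complement} if moreover $n(K_X+B)\sim 0$ there. We call $X/Z\ni z$ \emph{$\Rr$-complementary} if it has an $\Rr$-complement.

Suppose that $Z$ is a point and $X$ is $\Rr$-complementary. We write $\Compl(X)$ for the least $n$ such that $X$ has an $n$-complement. We call $X$ \emph{exceptional} if $(X,B)$ is klt for every $B\geq 0$ with $K_X+B\sim_{\Rr}0$. If $X$ is klt, its \emph{$\alpha$-invariant} is $\alpha(X):=\inf\{\lct(X;B)\mid B\in|-K_X|_{\Qq}\}$.
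\end{defn}

An effective $\Rr$-divisor $B\sim_{\Rr}-K_X$ is a convex combination of members of $|-K_X|_{\Qq}$. So a klt surface with $|-K_X|_{\Qq}\neq\emptyset$ and $\alpha(X)>1$ is exceptional.

\begin{lem}\label{lem: resolution}
Let $X$ be an exceptional surface and $f\colon\tilde X\to X$ its minimal resolution. Then $\tilde X$ is exceptional, $H^0(\tilde X,-mK_{\tilde X})=H^0(X,-mK_X)$ for all $m\geq 0$, and
$$\Compl(\tilde X)=\Compl(X)=\min\{m>0\mid H^0(X,-mK_X)\neq 0\}.$$
\end{lem}

\begin{proof}
The surface $X$ is klt, and $K_{\tilde X}+\Theta=f^*K_X$ with $\Theta\geq 0$. Hence $B\mapsto f^*B+\Theta$ is a crepant bijection between the effective anticanonical $\Rr$-divisors of $X$ and of $\tilde X$. It identifies $\frac1m|-mK_X|$ with $\frac1m|-mK_{\tilde X}|$. By exceptionality, the members of $\frac1m|-mK_X|$ are exactly the $m$-complements of $X$.
\end{proof}

The next two results are used only for the bound $\frac{21}{2}$.

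\begin{lem}[{\cite[Proposition 3.1.4]{Pro01}}]\label{lem: plt}
Let $X$ be a klt surface and let $(X,B)$ be lc but not klt, with $\lfloor B\rfloor=0$. Then there is a birational morphism $X'\to X$ with irreducible exceptional divisor $F$ such that $(X',F)$ is plt and $a(F,X,B)=0$.
\end{lem}

\begin{thm}[{\cite[Theorem 1.9(2)]{LS23}}]\label{thm: mld}
If $X$ is an exceptional del Pezzo surface, then $a(E,X,0)\geq\frac{3}{35}$ for every prime divisor $E$ over $X$.
\end{thm}

\section{The non-exceptional case}

This case is known, and follows from Shokurov's Inductive Theorem \cite[2.3]{Sho00}.

\begin{thm}[{\cite[Lemma 3.1 and Corollary 3.2]{Liu23}}]\label{thm: nonexceptional}
Let $X/Z\ni z$ be an $\Rr$-complementary surface. Assume that $\dim Z>0$, or that $Z$ is a point and $X$ is not exceptional. Then there is an $n$-complement with $n\in\{1,2,3,4,6\}$.
\end{thm}

\section{The exceptional case}

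\subsection{The cyclic cover}

We use the following notation until the end of Section \ref{sec: prime}.

\begin{setup}\label{setup}
Let $X$ be a smooth exceptional surface with $n:=\Compl(X)\geq 11$. Fix $D=\sum d_iD_i\in|-nK_X|$ and put $U:=X\setminus\Supp D$. Then $(X,\frac1nD)$ is klt, so $0<d_i<n$. Also $D\neq 0$, since a torsion canonical class on a smooth surface has order at most $6$.

Choose a rational $2$-form $\omega_0$ and a rational function $h$ with $\divv(h\omega_0^{\otimes n})=-D$. If $h$ were a $p$-th power for a prime $p\mid n$, then $\frac1pD$ would belong to $|-\frac npK_X|$, against the minimality of $n$. So $L:=\Cc(X)(h^{1/n})$ is a cyclic extension of degree $n$, with Galois group $G=\mu_n$. Put $\omega:=h^{1/n}\omega_0$. We say that a function, form or cohomology class $\eta$ has \emph{weight} $k\in\mathbb Z/n$ if $g^*\eta=g^k\eta$ for all $g\in G$. Thus $\omega$ has weight $1$.

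Let $V$ be the normalization of $U$ in $L$. Then $V\to U$ is \'etale, $G$ acts freely on $V$, and $\omega$ is regular and nowhere zero on $V$. Let $Y$ be a smooth projective $G$-equivariant compactification of $V$ such that $\Delta:=Y\setminus V$ is an snc divisor. Put $q:=h^1(Y,\Oo_Y)$.
\end{setup}

For a prime divisor $E$ over $Y$ and a rational $2$-form $\eta$, put $A(E,\eta):=1+\ord_E\eta$. If $E$ lies above a prime divisor $P$ over $X$ with ramification index $\varepsilon$, then the Hurwitz formula gives
\begin{equation}\label{eq: hurwitz}
A(E,\omega)=\varepsilon\cdot a(P,X,\tfrac1nD)>0.
\end{equation}
So $\omega$ is regular on $Y$. For $P=D_i$ we have $\varepsilon=\varepsilon_i:=n/\gcd(n,d_i)>1$. The following lemma extends \cite[Lemma 2.4]{Log26} to forms with poles.

\begin{lem}\label{lem: poles}
Let $\eta\notin\Cc\omega$ be a regular $2$-form on $V$ of weight $k$, where $1\leq k\leq n$. Then there are an index $i$ and a prime divisor $E$ above $D_i$ such that
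$$A(E,\eta)\leq-k\varepsilon_id_i/n.$$
In particular, $H^0(Y,K_Y+\Delta)=H^0(Y,K_Y)=\Cc\omega$.
\end{lem}

\begin{proof}
The quotient $\eta/\omega^k$ is $G$-invariant. It descends to a rational section $s$ of $-(k-1)K_X$ that is regular on $U$. For $E$ above $D_i$, the Hurwitz formula gives
$$\ord_{D_i}s=\frac{A(E,\eta)}{\varepsilon_i}+\frac{kd_i}{n}-1.$$
If the assertion fails, all these integers are greater than $-1$, so $s\in H^0(X,-(k-1)K_X)$. Since $k-1<n$, we get $k=1$ and $s$ is constant, a contradiction. The last statement follows because a logarithmic form satisfies $A(E,\eta)\geq 0$ for every $E$.
\end{proof}

As $p_g(Y)=1$, the surface $Y$ has a unique minimal model $S$, and $G$ acts regularly on $S$. We have $K_S^2\geq 0$ and $\chi(\Oo_S)=2-q\geq 0$. The form $\omega$ vanishes on every curve contracted by $Y\to S$, so $V$ is an open subset of $S$. Put $T:=S\setminus V$. This is a non-empty union of curves and points. Let $r$ be the number of irreducible curves in $T$. Noether's formula reads
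\begin{equation}\label{eq: noether}
n\,e(U)+e(T)+K_S^2=24-12q.
\end{equation}

\begin{lem}\label{lem: euler}
\begin{enumerate}
\item We have $h^1(\Oo_\Delta)\leq q$ and $b_1(\Delta)\leq 2q$. Moreover, $e(T)=b_0(T)-b_1(\Delta)+r$.
\item If $H^1(Y,\Cc)$ contains no faithful character of $G$, then $e(U)\geq 1$. This applies whenever $\varphi(n)>2q$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem: poles} and Serre duality, $H^2(\Oo_Y(-\Delta))\to H^2(\Oo_Y)$ is an isomorphism. So $H^1(\Oo_Y)\to H^1(\Oo_\Delta)$ is surjective. Any snc curve satisfies $b_1(\Delta)\leq 2h^1(\Oo_\Delta)$. Finally, $e(\Delta)-e(T)$ is the number of curves contracted by $Y\to S$.

(2) We may assume that $Y$ has a morphism to $X$. A subscript $1$ will denote the part of weight $1$ of cohomology with complex coefficients. By hypothesis and duality, $H^1(Y)_1=H^3(Y)_1=0$.

Each connected component of $\Delta$ contains a curve dominating some $D_i$, and such a curve has a non-trivial stabilizer. Hence $H^0(\Delta)_1=0$. For the same reason, only the components of $\Delta$ that are contracted to points of $X$ contribute to $H^2(\Delta)_1$. Their intersection matrix is negative definite, so $H^2(Y)_1\to H^2(\Delta)_1$ is surjective. The long exact sequence of $(Y,\Delta)$ now gives $H^1_c(V)_1=H^3_c(V)_1=0$.

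The class of $\omega$ in $H^2(Y)_1$ is non-zero and restricts to zero on $\Delta$, so $H^2_c(V)_1\neq 0$. Since $G$ acts freely on $V$, we have $e(U)=\sum_i(-1)^i\dim H^i_c(V)_1\geq 1$.

For the last sentence, $H^1(Y,\Cc)$ is defined over $\Qq$. If it contains one faithful character, then it contains all $\varphi(n)$ of them.
\end{proof}

\begin{lem}\label{lem: q}
If $n\geq 12$, or if $X$ is rational, then $q=0$.
\end{lem}

\begin{proof}
Suppose that $q\in\{1,2\}$. Then $e(T)\geq 2-2q$. Indeed, this follows from Lemma \ref{lem: euler}(1) if $r>0$, and $T$ is finite if $r=0$. By \eqref{eq: noether}, $n\,e(U)\leq 22-10q$.

If $q=2$, then $e(U)\leq 0$, so $H^1(Y,\Cc)$ contains a faithful character. Thus $\varphi(n)\leq 4$, which forces $n=12$. All weights of $H^1(Y,\Cc)$ are then units modulo $12$. The wedge product of two $1$-forms has even weight, so it is not a non-zero multiple of $\omega$. Therefore the Albanese image of $Y$ is a curve of genus $2$, on which $G$ acts faithfully. This is impossible, as automorphisms of such a curve have order at most $10$.

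So $q=1$. Since $\varphi(n)>2$, we have $e(U)\geq 1$ and $n\leq 12$. If $n=11$, then $G$ acts trivially on $H^1(Y,\Cc)$, so $X$ is not rational. Hence $n=12$ and $e(T)=K_S^2=0$. By Lemma \ref{lem: euler}(1), $T$ is an irreducible curve.

Now $S$ is minimal with $p_g=q=1$ and $K_S^2=0$, so $\kappa(S)=1$. Let $S\to C$ be its elliptic fibration, which is $G$-equivariant. Since $\chi(\Oo_S)>0$, the genus of $C$ is $q=1$. The non-zero divisor $\divv(\omega)$ is supported on $T$, so $T$ is the support of a fiber. Thus $G$ fixes a point of $C$, and acts on $C$ through a group of order at most $6$. Choose $g\neq 1$ acting trivially on $C$. A general fiber lies in $V$, so $g$ acts on it freely, hence by a translation. Then $g^*\omega=\omega$, a contradiction.
\end{proof}

When $q=0$, Lemma \ref{lem: euler} and \eqref{eq: noether} show that $\Delta$ is a disjoint union of trees of smooth rational curves, and that
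\begin{equation}\label{eq: budget}
n\,e(U)+b_0(T)+r+K_S^2=24,\qquad e(U)\geq 1,\qquad b_0(T)\geq 1.
\end{equation}

\begin{cor}\label{cor: 22}
We have $n\leq 22$. If $n\geq 12$, then $e(U)=1$.
\end{cor}

\begin{proof}
Assume that $n\geq 12$. By Lemma \ref{lem: q} and \eqref{eq: budget}, $n\leq 23$ and $e(U)=1$. The space $H^2(S,\Cc)$ has dimension at most $22$. It contains an invariant ample class and all $\varphi(n)$ faithful characters (cf. \cite[Lemma 3.1]{Log26}). So $n\neq 23$.
\end{proof}

\begin{lem}\label{lem: pencil}
If $e(X\setminus\Supp D')=1$ for every $D'\in|-nK_X|$, then $h^0(X,-nK_X)=1$. In particular, $h^0(X,-nK_X)=1$ if $n\geq 12$.
\end{lem}

\begin{proof}
Otherwise $D$ belongs to a pencil in $|-nK_X|$. Let $X^\circ$ be the complement of its base locus, including its fixed curves. We get a morphism $X^\circ\to\Pp^1$. By hypothesis, every fiber has the same Euler number $c=e(X^\circ)-1$. Then $e(X^\circ)=2c$, so $c=1$.

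A general fiber is a smooth curve contained in $U$. As its Euler number is positive, it has a component isomorphic to $\mathbb A^1$ or $\Pp^1$. This component is simply connected, so it lifts to $V$. Thus $S$ contains uncountably many rational curves, which contradicts $p_g(S)=1$.
\end{proof}

\subsection{An identity of Chevalley--Weil type}

Let $\saw{x}:=\frac12(\{x\}-\{-x\})$, where $\{x\}$ is the fractional part. So $\saw{x}=\{x\}-\frac12$ if $x\notin\mathbb Z$, and $\saw{x}=0$ if $x\in\mathbb Z$.

\begin{prop}\label{prop: sawtooth}
Assume that $q=0$. Then there are integers $m_j$, for $1\leq j<\frac n2$, such that $\Phi(k):=\sum_jm_j\saw{jk/n}$ satisfies
$$\Phi(1)=-1,\qquad\Phi(k)=0\quad\text{for }2\leq k\leq n-2.$$
\end{prop}

\begin{proof}
Let $W\to X$ be a log resolution of $(X,D)$ that is an isomorphism over $U$. Let $\Gamma=\sum\Gamma_i$ be the reduced preimage of $\Supp D$, and let $K_W+B_W$ be the pullback of $K_X+\frac1nD$. Write $B_W=\sum\beta_i\Gamma_i$, so that $n\beta_i\in\mathbb Z$. For $k\in\mathbb Z$, define
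$$M_k:=-kK_W-\lfloor kB_W\rfloor\equiv\sum_i\{k\beta_i\}\Gamma_i,\qquad N_k:=\Gamma-M_{-k}.$$

Let $\pi\colon Y'\to W$ be the normalization of $W$ in $L$, and $\Delta'$ the reduced preimage of $\Gamma$. A function of weight $-k$ has the form $s/\omega^k$, where $s$ is a rational section of $kK_W$. Its order along a divisor above $\Gamma_i$ is a positive multiple of $\ord_{\Gamma_i}s+k\beta_i$. Hence the parts of weight $-k$ of $\pi_*\Oo_{Y'}$ and $\pi_*\Oo_{Y'}(-\Delta')$ are $\Oo_W(-M_k)$ and $\Oo_W(-N_k)$ respectively (cf. \cite[\S3]{EV92}).

Put $\delta_k:=1$ if $n\mid k$, and $\delta_k:=0$ otherwise. The surface $Y'$ has quotient singularities. So $H^1(\Oo_{Y'})=0$, and $H^2(\Oo_{Y'})$ is one-dimensional of weight $-1$. Thus
$$\chi(-M_k)=\delta_k+\delta_{k-1}.$$
Every divisor above a $D_i$ appears on $Y'$, so Lemma \ref{lem: poles} gives $H^0(K_{Y'}+\Delta')=\Cc\omega$. As in Lemma \ref{lem: euler}(1), it follows that $H^1(\Oo_{\Delta'})=0$. Therefore $\chi(-N_k)=\chi(-M_k)-c_k$, where $c_k$ is the multiplicity of the weight $-k$ in $H^0(\Oo_{\Delta'})$. This is a permutation representation, so $c_k=c_{-k}$.

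Put $\mu_i:=(K_W+\Gamma)\cdot\Gamma_i\in\mathbb Z$. Since $N_{-k}=\Gamma-M_k$, Riemann--Roch gives
$$\delta_{k-1}-\delta_{k+1}+c_k=\chi(-M_k)-\chi(-N_{-k})=(M_k-\hf\Gamma)\cdot(K_W+\Gamma)=\sum_i\mu_i(\{k\beta_i\}-\hf).$$
Subtract the same equation for $-k$ and divide by $2$. We obtain
$$\sum_i\mu_i\saw{k\beta_i}=\delta_{k-1}-\delta_{k+1}.$$
The function $\saw{x}$ is odd, has period $1$, and vanishes on $\frac12\mathbb Z$. So we may take
$$m_j:=\sum_{n\beta_i\equiv-j}\mu_i-\sum_{n\beta_i\equiv j}\mu_i,$$
where the congruences are modulo $n$.
\end{proof}

\begin{thm}\label{thm: list}
In Set-up \ref{setup}, we have $n\in\{11,13,14,17,19\}$.
\end{thm}

\begin{proof}
By Corollary \ref{cor: 22}, we must exclude $12,15,16,18,20,21,22$. For these values $q=0$, so Proposition \ref{prop: sawtooth} applies. The number
$$\iota_k(j):=\tfrac jn+\saw{kj/n}-\saw{(k+1)j/n}$$
counts the multiples of $n$ in the interval $[kj,(k+1)j]$, where an endpoint counts as $\frac12$. Put
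$$I_k:=\sum_jm_j\iota_k(j)=\sum_j\frac{jm_j}{n}+\Phi(k)-\Phi(k+1).$$
Since $j<\frac n2$, we have $I_1=0$. So $\sum_jjm_j/n=1$, and therefore
$$I_k=1\quad\text{for }2\leq k\leq n-3.$$
Counting multiples gives the following table.
\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|l|l}
$n$ & values of $I_k$ & relation\\ \hline
$12$ & $I_2=\hf m_4+m_5$,\ \ $I_3=\hf(m_3+m_4)$, & $I_2-I_3+I_4=2m_5$\\
 & $I_4=\hf m_3+m_5$ & \\ \hline
$15$ & $I_4=\hf(m_3+m_6)+m_7$,\ \ $I_5=\hf(m_3+m_5+m_6)$, & $I_4-I_5+I_6=2m_7$\\
 & $I_6=\hf m_5+m_7$ & \\ \hline
$16$ & $I_3=\hf m_4+m_5$,\ \ $I_4=\hf m_4+m_7$,\ \ $I_6=m_5+m_7$ & $I_4-I_3+I_6=2m_7$\\ \hline
$18$ & $I_2=\hf m_6+m_7+m_8$,\ \ $I_3=m_5+\hf m_6$, & $I_2-I_3+I_5-I_6+I_7=3m_7$\\
 & $I_5=\hf(m_3+m_6)+m_7$, & \\
 & $I_6=\hf(m_3+m_6)+m_8$,\ \ $I_7=m_5+m_7$ & \\ \hline
$20$ & $I_2=m_7+m_8+m_9$,\ \ $I_7=\hf m_5+m_8$, & $I_2+I_7-I_8=2m_8$\\
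 & $I_8=\hf m_5+m_7+m_9$ & \\ \hline
$21$ & $I_4=m_5+m_9+m_{10}$,\ \ $I_8=m_5+\hf m_7+m_{10}$, & $I_4-I_8+I_9=2m_9$\\
 & $I_9=\hf m_7+m_9$ & \\ \hline
$22$ & $I_2=m_8+m_9+m_{10}$,\ \ $I_4=m_5+m_9+m_{10}$, & $I_2+I_4-I_6-I_8+I_9=3m_9$\\
 & $I_6=m_7+m_{10}$,\ \ $I_8=m_5+m_8+m_{10}$, & \\
 & $I_9=m_7+m_9$ &
\end{tabular}
\end{center}
In each relation the left side equals $1$, while the right side is divisible by $2$ or by $3$. This is a contradiction.
\end{proof}

\subsection{Prime indices}\label{sec: prime}

We now make a specific choice of $Y$. Starting from $S$, blow up each isolated point of $T$ once, and then repeatedly blow up the points at which the total transform of $T$ is not snc. A \emph{fork} is a component of $\Delta$ that meets at least three other components. Its \emph{valency} is the number of components that it meets.

\begin{lem}\label{lem: fork}
Assume that $n$ is prime, $q=0$ and $r<n$. Let $\Delta_0$ be a connected component of $\Delta$ whose image in $S$ is a curve.
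\begin{enumerate}
\item Every $(-1)$-curve in $\Delta_0$ is a fork.
\item Every component of $\Delta_0$ is $G$-invariant, and every fork in $\Delta_0$ is fixed pointwise.
\item If $F\subset\Delta_0$ is a fork of valency $v$ with $F^2\geq 2-v$, then $A(F,\omega)=n-1$ and $h^0(X,-nK_X)\geq 2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A $(-1)$-curve is exceptional over $S$. If it is not a fork, then it comes from blowing up a smooth point or an ordinary node of the total transform of $T$. We blow up such a point only if it is a node of an irreducible component. That would create a cycle in $\Delta$, which is impossible.

(2) Since $r<n$ and $n$ is prime, each curve in $T$ is invariant. Hence so is $\Delta_0$. Let $E_j$ be the unique prime divisor above $D_j$. We have $\varepsilon_j=n$ and $A(E_j,\omega)=n-d_j$, and $G$ fixes the center of $E_j$ on $Y$ pointwise.

Let $F$ be a fork as in (3), and let $\tilde F$ be the union of its translates. If $F$ is not invariant, then its $n$ translates are pairwise disjoint, because $\Delta_0$ has no cycle. In either case, $K_Y+\Delta_0+\tilde F$ has degree $v-2+F^2\geq 0$ on each component of $\tilde F$. As $\Delta_0$ is connected and $q=0$, we have $H^1(Y,K_Y+\Delta_0)=0$. So there is a form
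$$\eta\in H^0(Y,K_Y+\Delta_0+\tilde F)\setminus H^0(Y,K_Y+\Delta_0)$$
of some weight $k$, with $1\leq k\leq n$. Put $t_j:=\ord_{E_j}\tilde F$. Since $(Y,\Delta_0)$ is lc,
\begin{equation}\label{eq: tj}
A(E_j,\eta)\geq-t_j\quad\text{for all }j.
\end{equation}
By Lemma \ref{lem: poles}, there is an index $i$ with
\begin{equation}\label{eq: ti}
t_i\geq kd_i>0.
\end{equation}
Thus $\tilde F$ contains a fixed point, and $F$ is invariant.

By (1), this applies to every $(-1)$-curve in $\Delta_0$. Every other exceptional curve in $\Delta_0$ occurs in the sequence of blow-ups leading to some $(-1)$-curve, so it is invariant too. Hence all components of $\Delta_0$ are invariant. A fork is then a smooth rational curve with at least three fixed points, so it is fixed pointwise.

(3) We keep $\eta$, $k$ and $i$ from the proof of (2). Now $\tilde F=F$ and $A(F,\eta)=-1$. Put $A:=A(F,\omega)\geq 1$. Near a general point of $F$, choose analytic coordinates $x,y$ with $F=\{x=0\}$, where $x$ has some weight $w$ and $y$ is invariant. Comparing leading terms of $\omega$ and $\eta$ gives
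\begin{equation}\label{eq: weights}
Aw\equiv 1,\qquad -w\equiv k\pmod n.
\end{equation}
So $kA\equiv-1\pmod n$, and $kA\geq n-1$. Since $\divv(\omega)\geq(A-1)F$, we have
\begin{equation}\label{eq: compare}
n-d_j=A(E_j,\omega)\geq a(E_j,Y,F)+At_j\quad\text{for all }j.
\end{equation}
Here $a(E_j,Y,F)\geq 0$, with equality only if $E_j=F$. By \eqref{eq: ti} and \eqref{eq: compare},
$$n-d_i\geq At_i\geq Akd_i\geq(n-1)d_i.$$
So $d_i=1$ and equality holds throughout. It follows that $E_i=F$, $t_i=k=1$ and $A=n-1$.

By \eqref{eq: compare}, $t_j\leq 1$ for all $j$. The function $\psi:=\eta/\omega$ is invariant and non-constant, and it is regular on $U$. By \eqref{eq: tj},
$$n\ord_{D_j}\psi=A(E_j,\eta)-A(E_j,\omega)\geq-1-(n-d_j)\geq-n.$$
Hence $\divv(\psi)+D\geq 0$, and $h^0(X,D)\geq 2$.
\end{proof}

\begin{thm}\label{thm: 17 19}
If $n\in\{17,19\}$, then the intersection matrix of $\Supp D$ is negative definite. In particular, $\kappa(-K_X)=0$.
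\end{thm}

\begin{proof}
We have $q=0$, and $r\leq 6$ by \eqref{eq: budget}. Let $\Delta_0$ be as in Lemma \ref{lem: fork}. By Lemmas \ref{lem: pencil} and \ref{lem: fork}(3), every fork $F\subset\Delta_0$ of valency $v$ satisfies $-F^2\geq v-1$. So $\Delta_0$ contains no $(-1)$-curve, and it maps isomorphically into $S$. It is therefore a tree of at most $6$ smooth rational curves. As $K_S$ is nef, each has self-intersection at most $-2$.

Two forks cannot meet, since the fixed locus of $G$ is smooth. A tree with two non-adjacent forks has at least $7$ vertices. So $\Delta_0$ has at most one fork. If it has none, then it is a chain, and it is negative definite.

Otherwise, $\Delta_0$ consists of a fork $F$ and chains of lengths $\ell_1,\dots,\ell_v$ with $\sum\ell_i\leq 5$. It is negative definite provided that $-F^2>\sum\ell_i/(\ell_i+1)$. If $v=3$, this sum is at most $\frac{11}{6}<2$. If $v\geq 4$, it is at most $\frac52<v-1$. So the inequality holds.

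The remaining connected components of $\Delta$ are single $(-1)$-curves. Thus $\Delta$ is negative definite, and so is its total transform on a model that dominates $X$. This total transform supports the pullback of any divisor supported on $D$. The theorem follows.
\end{proof}

The next lemma is needed only for the $\alpha$-invariant.

\begin{lem}\label{lem: 11}
If $n=11$, $X$ is rational and $-K_X$ is big, then $h^0(X,-11K_X)=1$.
\end{lem}

\begin{proof}
We have $q=0$ by Lemma \ref{lem: q}. Since $D$ is an arbitrary member of $|-11K_X|$, by Lemma \ref{lem: pencil} it is enough to prove that $e(U)=1$. Suppose not. As $D$ is big, $T$ supports a big divisor. So \eqref{eq: budget} shows that $K_S^2=0$ and that $T$ is an irreducible curve with $T^2>0$. The divisor $\divv(\omega)$ on $S$ is a multiple of $T$, so it is zero. By adjunction, the rational curve $T$ is singular. Its singularities are unibranch, because $\Delta$ is a tree.

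Let $C\cong\Pp^1$ be the strict transform of $T$ on $Y$. Over each singular point of $T$, the curve $C$ meets a $(-1)$-curve $F$. By Lemma \ref{lem: fork}, $F$ is fixed pointwise and $A(F,\omega)=n-1$. By \eqref{eq: weights}, a local coordinate of $C$ at $C\cap F$ has weight $-1$.

Hence $G$ has a second fixed point $p$ on $C$, where a local coordinate of $C$ has weight $1$. By the previous paragraph, $p$ lies over a smooth point of $T$. Linearize the action on $S$ at this point. As $\omega$ is non-zero there and has weight $1$, the two coordinates have weights $1$ and $0$. So $G$ fixes pointwise a curve transverse to $T$. This is impossible, since $G$ acts freely on $V$.
\end{proof}

\subsection{Del Pezzo surfaces with large $\alpha$-invariant}

In this subsection $X$ may be singular.

\begin{thm}\label{thm: lct}
Let $X$ be an exceptional del Pezzo surface with $n:=\Compl(X)\geq 11$, and let $D\in|-nK_X|$. Then $\lct(X;D)\leq\frac56$ if $n=11$, and $\lct(X;D)\leq\frac34$ otherwise.
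\end{thm}

\begin{proof}
Apply Theorems \ref{thm: list} and \ref{thm: 17 19} and Lemmas \ref{lem: pencil} and \ref{lem: 11} to the minimal resolution. We get $n\in\{11,13,14\}$ and $h^0(X,-nK_X)=1$. Assume that $c:=\lct(X;D)>\frac34$. Then $D$ is reduced. We must show that $n=11$ and $c=\frac56$.

Put $P(k):=\chi(\Oo_X(-kK_X))$. By Kawamata--Viehweg vanishing, $P(k)=h^0(X,-kK_X)$ for $k\geq 0$. By Serre duality, $P(k)=P(-1-k)$. The sheaf
$$\Ll_k:=\Oo_X(-kK_X)/\Oo_X(-kK_X-D)$$
is torsion-free of rank one on $D$, and $\chi(\Ll_k)=P(k)-P(n-1-k)$. Hence
\begin{equation}\label{eq: chiD}
\chi(\Oo_D)=1,\qquad\chi(\Ll_1)=\chi(\Ll_{-1})=0.
\end{equation}

\medskip

\noindent\textbf{Case 1}: $c=1$. Then $D$ is a nodal curve. Let $\nu\colon\tilde D\to D$ be its normalization and $\delta$ the number of its nodes. Let $s$ be the number of smooth points of $D$ at which $K_X$ is not Cartier.

Let $\tilde\Ll_{\pm}$ be the line bundle $\nu^*\Ll_{\pm1}/\text{torsion}$. At a node where $K_X$ is Cartier, each inclusion $\Ll_{\pm1}\subset\nu_*\tilde\Ll_{\pm}$ has colength one. At a point where $K_X$ is not Cartier, the image of $\Oo_X(-K_X)\otimes\Oo_X(K_X)\to\Oo_X$ lies in the maximal ideal. So the injection $\tilde\Ll_+\otimes\tilde\Ll_-\to\Oo_{\tilde D}$ vanishes at every point of $\tilde D$ above such a point. Riemann--Roch on $\tilde D$ and \eqref{eq: chiD} give
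$$0=\chi(\Ll_1)+\chi(\Ll_{-1})\leq 2\chi(\Oo_{\tilde D})-2\delta-s=2-s.$$

At a smooth point of $D$ where $K_X$ is Cartier, $D$ is Cartier, so $X$ is smooth. The different of $(X,D)$ on $\tilde D$ is thus supported on at most $2\delta+s$ points, and its coefficients are at most $1$. By adjunction,
$$(K_X+D)\cdot D\leq-2\chi(\Oo_{\tilde D})+2\delta+s=s-2\leq 0.$$
This contradicts the ampleness of $K_X+D\sim-(n-1)K_X$.

\medskip

\noindent\textbf{Case 2}: $\frac34<c<1$. Apply Lemma \ref{lem: plt} to $(X,cD)$. We get $X'\to X$ with exceptional curve $F\cong\Pp^1$ over a point $x$. Let $D'$ be the strict transform of $D$. The different of $(X',F+cD')$ on $F$ has degree $2$. Its non-zero coefficients are $1-u_1,\dots,1-u_N$, where
$$u_j=\frac{1-k_jc}{o_j}.$$
Here $o_j$ is the order of the cyclic quotient singularity of $X'$ at the $j$-th point, and $k_j/o_j$ is the local intersection number of $D'$ and $F$ there. Log canonicity gives $k_j\in\{0,1\}$. Since $D'$ meets $F$, we may assume that $k_N=1$.

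We have $\sum u_j=N-2$ and $0<u_j\leq\frac12$, and $u_j<\frac14$ whenever $k_j=1$. So $N=3$ and $\frac34<u_1+u_2<1$. This forces $k_1=k_2=0$ and $\{o_1,o_2\}=\{2,3\}$. Then $u_3=\frac16$, so $o_3=1$ and $c=\frac56$.

It remains to exclude $n=13,14$. We have $D'\cdot F=1$ and $(K_{X'}+F)\cdot F=-\frac56$. Let $-b$ be the self-intersection of the strict transform of $F$ on the minimal resolution of $X'$. Then $F^2=-\ell/6$, where $\ell=6b-5$ or $\ell=6b-7$ according to the type of the point of order $3$. Hence
$$a(F,X,0)=\frac5\ell,\qquad\ord_FD=\frac6\ell,\qquad a(F,X,\tfrac1nD)=\frac{5n-6}{n\ell}.$$
Since $nK_X+D\sim 0$, the integer $\ell$ divides $5n-6$.

Suppose that $\ell=1$. Then $x$ is the contraction of a chain of curves with self-intersections $-2,-1,-3$, so it is a smooth point of $X$. As $(X,D)$ is not lc at $x$, the curve $D$ has there a planar singularity that is not a node. Thus $h^1(\Oo_D)>0$. This contradicts \eqref{eq: chiD}, because $D$ is reduced and connected.

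So $\ell>1$, and $\ell$ is prime to $6$. For $n=14$ this is impossible, as $5n-6=64$. For $n=13$ we get $\ell=59$ and $a(F,X,0)=\frac{5}{59}<\frac{3}{35}$, which contradicts Theorem \ref{thm: mld}.
\end{proof}

\section{Proof of the main theorems}

We first give the examples. They are obtained from four lines in the plane, in the manner of Alexeev and Liu \cite{AL19}. We make no claim that these surfaces are new.

\begin{ex}\label{ex: lines}
Let $w_1,\dots,w_4$ be positive integers with sum $n$ and greatest common divisor $1$. Let $L_1,\dots,L_4\subset\Pp^2$ be general lines, and put $B:=\sum(1-\frac{w_i}{n})L_i$. Then $(\Pp^2,B)$ is klt and $n(K_{\Pp^2}+B)\sim 0$.

For coprime positive integers $s,t$, the toric divisor over $L_i\cap L_j$ along which $L_i$ and $L_j$ have orders $s$ and $t$ has log discrepancy $(sw_i+tw_j)/n$. Let $X'\to\Pp^2$ extract all these divisors with $sw_i+tw_j=n$, for all pairs $i\neq j$. The strict transforms $L_i'$ satisfy
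$$(L_i')^2=1-\sum_{j\neq i}\max\{s/t\mid sw_i+tw_j=n,\ \gcd(s,t)=1\},$$
where the maximum of the empty set is $0$. This gives the following values.
\begin{center}
\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|c|c||c|c|c}
$n$ & $(w_i)$ & $-(L_i')^2$ & $n$ & $(w_i)$ & $-(L_i')^2$\\ \hline
$5$ & $(1,1,1,2)$ & $10,10,10,5$ & $11$ & $(1,2,3,5)$ & $22,11,\frac{11}{2},\frac{11}{6}$\\
$7$ & $(1,1,2,3)$ & $14,14,7,\frac72$ & $13$ & $(1,3,4,5)$ & $26,\frac{13}{2},\frac{13}{3},\frac{13}{6}$\\
$8$ & $(1,2,2,3)$ & $16,4,4,\frac{16}{5}$ & $14$ & $(2,3,4,5)$ & $\frac{17}{4},6,\frac52,\frac43$\\
$9$ & $(1,2,3,3)$ & $18,9,2,2$ & $17$ & $(2,3,5,7)$ & $17,\frac{17}{2},\frac{17}{4},\frac{17}{10}$\\
$10$ & $(1,2,3,4)$ & $20,\frac{11}{4},4,\frac53$ & $19$ & $(3,4,5,7)$ & $\frac{19}{2},\frac{19}{3},\frac{19}{6},\frac{19}{12}$
\end{tabular}
\end{center}
The curves $L_i'$ are pairwise disjoint, except that $L_2'\cdot L_3'=1$ for $n=10,14$, and $L_1'\cdot L_4'=1$ for $n=14$. So $\sum L_i'$ is negative definite in every case.

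Let $B'$ be the strict transform of $B$. For $0<\epsilon\ll 1$, a $(K_{X'}+(1+\epsilon)B')$-MMP contracts exactly the four curves $L_i'$. It ends with a projective klt surface $X_n$ such that $nK_{X_n}\sim 0$ and $a(L_i,X_n,0)=w_i/n$. If $mK_{X_n}\sim 0$, then every $mw_i/n$ is an integer, so $n\mid m$. Therefore $\Compl(X_n)=n$.
\end{ex}

\begin{ex}\label{ex: alpha}
Take $n=19$ above. Let $E$ be the toric divisor over $L_1\cap L_3$ with $(s,t)=(1,3)$. Then $a(E,X_{19},0)=\frac{18}{19}$. Let $X\to X_{19}$ extract $E$. Then $X$ is klt, $-K_X\sim_{\Qq}\frac1{19}E$ and $E^2<0$. So $\frac{1}{19}E$ is the only member of $|-K_X|_{\Qq}$.

The curve $L_3'$ contains exactly two singular points of $X'$, which lie over $L_1\cap L_3$ and $L_3\cap L_4$. The center of $E$ on $X'$ is the first of them. Resolving both points torically, we see that the image of $L_3'$ in $X_{19}$ has a resolution whose exceptional divisor is a chain containing $E$. Hence $(X,E)$ is plt, and $\alpha(X)=19$.
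\end{ex}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: nonexceptional}, we may assume that $Z$ is a point and $X$ is exceptional. By Lemma \ref{lem: resolution}, we may assume that $X$ is smooth. Then either $\Compl(X)\leq 10$, or Theorem \ref{thm: list} applies. In both cases $\Compl(X)\in\Nn$.

The values $1,2,3,4,6$ are attained by K3 surfaces and bielliptic surfaces. The other elements of $\Nn$ are attained in Example \ref{ex: lines}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 14}]
By Theorem \ref{thm: main}, it suffices to exclude $\Compl(X)\in\{17,19\}$. In that case $X$ is exceptional by Theorem \ref{thm: nonexceptional}. Then $\kappa(-K_X)=0$ by Lemma \ref{lem: resolution} and Theorem \ref{thm: 17 19}, a contradiction. On Totaro's surface $X_{154}\subset\Pp(77,45,19,14)$ we have $-K_X=\Oo_X(1)$, so $h^0(X,-mK_X)=0$ for $0<m<14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: alpha}]
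We may assume that $\alpha(X)>1$, so that $X$ is exceptional. Let $n:=\Compl(X)$ and $D\in|-nK_X|$. Since $K_X\not\equiv 0$, we have $D\neq 0$. Hence
$$\alpha(X)\leq n\cdot\lct(X;D)\leq n\leq 19.$$
Assume that $-K_X$ is ample. If $n\leq 10$, then $\alpha(X)\leq 10$. Otherwise, Theorems \ref{thm: 14} and \ref{thm: lct} give
$$\alpha(X)\leq\max\{11\cdot\tfrac56,\ 14\cdot\tfrac34\}=\tfrac{21}{2}.$$
The bounds are attained by Example \ref{ex: alpha} and by $X_{154}$ \cite[Section 8]{Tot22}.
\end{proof}

\section{Further remarks}

\begin{rem}[A single index]
An $n$-complement of $X$ is also an $mn$-complement for every $m\geq 1$. So every $\Rr$-complementary surface has an $N$-complement for
$$N=2^3\cdot 3^2\cdot 5\cdot 7\cdot 11\cdot 13\cdot 17\cdot 19.$$
The examples in the proof of Theorem \ref{thm: main} show that every integer with this property is a multiple of $N$.
\end{rem}

\begin{rem}[Dependence on classification]
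The proofs of Theorems \ref{thm: main} and \ref{thm: 14} use neither a computer nor a classification of automorphisms of K3 surfaces. The proof of Theorem \ref{thm: mld} in \cite{LS23} is computer-assisted. We used it once, to exclude $(n,\ell)=(13,59)$ in Theorem \ref{thm: lct}. Without it, our argument gives $\alpha(X)\leq\frac{65}{6}$ for klt del Pezzo surfaces.
\end{rem}

\begin{rem}[Pairs]
For a pair with standard coefficients, the minimal complement index can be $66$ \cite{Log26}. Our argument does not apply to such pairs. Their cyclic covers may be branched along curves on which the complement agrees with the given boundary, and Lemma \ref{lem: poles} does not bound logarithmic poles along these curves.
\end{rem}

\begin{thebibliography}{BHPV04}

\bibitem[AL19]{AL19} V. Alexeev and W. Liu, \emph{Open surfaces of small volume}, Algebr. Geom. \textbf{6} (2019), 312--327.

\bibitem[BHPV04]{BHPV04} W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

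\bibitem[Bir19]{Bir19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. (2) \textbf{190} (2019), 345--463.

\bibitem[Bla95]{Bla95} R. Blache, \emph{The structure of l.c. surfaces of Kodaira dimension zero, I}, J. Algebraic Geom. \textbf{4} (1995), 137--179.

\bibitem[ETW22]{ETW22} L. Esser, B. Totaro, and C. Wang, \emph{Calabi--Yau varieties of large index}, arXiv:2209.04597.

\bibitem[EV92]{EV92} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, DMV Seminar \textbf{20}, Birkh\"auser, 1992.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[Liu23]{Liu23} J. Liu, \emph{Remark on complements on surfaces}, Forum Math. Sigma \textbf{11} (2023).

\bibitem[LS23]{LS23} J. Liu and V. V. Shokurov, \emph{Optimal bounds on surfaces}, arXiv:2305.19248.

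\bibitem[Log26]{Log26} K. Loginov, \emph{Complements on log surfaces and threefolds}, arXiv:2612.26941.

\bibitem[Pro01]{Pro01} Yu. G. Prokhorov, \emph{Lectures on complements on log surfaces}, MSJ Memoirs \textbf{10}, Math. Soc. Japan, 2001.

\bibitem[Sho00]{Sho00} V. V. Shokurov, \emph{Complements on surfaces}, J. Math. Sci. (New York) \textbf{102} (2000), 3876--3932.

\bibitem[Tot22]{Tot22} B. Totaro, \emph{Klt varieties with conjecturally minimal volume}, arXiv:2210.11354.

\bibitem[Zha91]{Zha91} D.-Q. Zhang, \emph{Logarithmic Enriques surfaces}, J. Math. Kyoto Univ. \textbf{31} (1991), 419--466.

\end{thebibliography}

\end{document}
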